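\documentclass[10pt, a4paper]{amsart}

\usepackage{amsmath, amsthm, amssymb, mathtools}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\def\C{\mathbb{C}}
\def\Q{\mathbb{Q}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\T{\mathbb{T}}
\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Alb}{Alb}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\vol}{vol}

\title{Direct summands of products of Jacobians up to isogeny}
\author{Claude}
\date{Autonomous unpublished manuscript}

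\begin{document}

\begin{abstract}
We prove that no abelian variety isogenous to a very general principally polarized complex abelian variety of dimension at least $4$ is a direct summand of a product of Jacobians. The bound on the dimension is optimal. This extends a theorem of Engel--de Gaay Fortman--Schreieder from principal polarizations to polarizations of every type. It follows that, for every member $B$ of such an isogeny class, the integral Hodge conjecture for $1$-cycles fails on $B\times\widehat{B}$. The proof combines the rigidity of a normal function with an isoperimetric estimate for harmonic volumes.
\end{abstract}

\maketitle

\section{Introduction}

Is every complex abelian variety isogenous to a direct summand of a product of Jacobians? Here the direct summand is taken in the category of abelian varieties, with no condition on polarizations.

For an abelian variety $B$, let $e(B)$ be the least positive integer $n$ such that multiplication by $n$ on $B$ factors through a product of Jacobians. Thus $B$ is a direct summand of a product of Jacobians exactly when $e(B)=1$. By work of Beckmann--de Gaay Fortman \cite{BdGF} and Voisin \cite{Voi22}, this happens if and only if $B\times\widehat{B}$ satisfies the integral Hodge conjecture for $1$-cycles, where $\widehat{B}$ is the dual of $B$. The first examples with $e(B)>1$ were found in \cite{EGFS}.

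\begin{thm}[Engel--de Gaay Fortman--Schreieder]\label{thm:EGFS}
If $A$ is a very general principally polarized abelian variety of dimension at least $4$, then $e(A)$ is even.
\end{thm}

This is a restatement of \cite[Corollary 1.5]{EGFS}, according to which every isogeny from a product $A\times Y$ to a product of Jacobians has even degree. Indeed, a factorization $A\to J\to A$ of multiplication by $n$ gives an isogeny $A\times\ker(J\to A)^0\to J$ whose kernel is killed by $n$.

Theorem \ref{thm:EGFS} leaves open the possibility that the defect can be removed by an isogeny. It applies to the abelian varieties which admit an isogeny of odd degree to a principally polarized one, but isogenies of even degree lead to infinitely many other polarization types. Its proof uses principally polarized degenerations attached to regular matroids, and the subsequent divisibility results of Engel--Schreieder \cite{ES} also concern principal polarizations. On the other hand, de Gaay Fortman--Schreieder \cite{dGFS} showed that no power of $A$ is isogenous to a product of Jacobians. That statement allows all isogenies, but it does not allow an arbitrary complementary factor.

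\subsection{Main result}
We answer the opening question in the negative.

\begin{thm}\label{thm:main}
Let $A$ be a very general principally polarized abelian variety of dimension $g\geq 4$, and let $B$ be any abelian variety isogenous to $A$.
\begin{enumerate}
\item The integer $e(B)$ is even. In particular, $B$ is not a direct summand of a product of Jacobians.
\item The integer $e(B)$ is divisible by $e(A')$, where $A'$ is a very general principally polarized abelian variety of dimension $\lfloor g/2\rfloor$.
\end{enumerate}
\end{thm}

The assumption $g\geq 4$ cannot be weakened. Every abelian variety is isogenous to a principally polarized one, and in dimension at most $3$ the latter is a product of Jacobians \cite{OU}.

The main step is the following theorem, which treats exactly the polarization types that are out of reach of Theorem \ref{thm:EGFS}. Its proof is independent of \cite{EGFS}.

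\begin{thm}\label{thm:even-type}
Let $g\geq 3$, and let $B$ be a very general abelian variety with a polarization of type $(d_1,\dots,d_g)$. If $d_g/d_1$ is even, then $e(B)$ is even.
\end{thm}

Here is the idea. A factorization of multiplication by $n$ gives a $1$-cycle on $B\times \widehat{B}$, which spreads out over a cover of the moduli space. For suitable triples of integral $1$-forms, the image of this cycle in the corresponding torus $\R^3/\Z^3$ is a boundary, and so encloses a volume in $\R/\Z$. This is a harmonic volume in the sense of B.~Harris \cite{Har}. The infinitesimal method of Green and Voisin \cite{Gre}, \cite[Chapter 7]{Voi03} shows that it does not vary with $B$. Near a well-chosen cusp the image of the cycle has arbitrarily small area, so the volume is zero. Finally, when $d_g/d_1$ is even, an explicit integral combination of these volumes equals $n/2$. The degree and the ramification of the cover play no role.

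\subsection{Applications to cycles on abelian varieties}
The first application concerns the integrality of the Fourier transform, a question raised by Moonen--Polishchuk \cite{MP}. It shows that integrality cannot be achieved by an isogeny, even in cohomology.

\begin{cor}\label{cor:hodge}
Let $B$ be as in Theorem \ref{thm:main}, with Poincar\'e line bundle $\mc{P}$.
\begin{enumerate}
\item No odd multiple of $c_1(\mc{P})^{2g-1}/(2g-1)!$ is algebraic. Hence $\ch(\mc{P})\in H^*(B\times\widehat{B},\Z)$ is not algebraic, and the integral Hodge conjecture for $1$-cycles fails on $B\times\widehat{B}$.
\item Let $Y$ be a smooth projective variety of dimension $g$ whose Albanese variety is a product of Jacobians, for instance a product of symmetric powers of curves. Every dominant rational map $Y\dashrightarrow B$ has even degree.
\end{enumerate}
\end{cor}

Let $N_h$ be the least positive integer such that $N_h\cdot\theta^{h-1}/(h-1)!$ is algebraic on a very general principally polarized abelian variety $(A',\theta)$ of dimension $h$. These integers are studied in \cite{EGFS} and \cite{ES}. The next corollary carries every divisibility property of $N_h$ at odd primes over to a whole isogeny class.

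\begin{cor}\label{cor:minimal}
Let $B$ be as in Theorem \ref{thm:main}. Then $N_{\lfloor g/2\rfloor}$ divides $2e(B)$.
\end{cor}

\subsection{Structure of the paper}
In Section \ref{sec:prelim} we express $e(B)$ in terms of $1$-cycles and study it in families. Section \ref{sec:volumes} contains two lemmas on volumes enclosed by surfaces in real tori. In Section \ref{sec:rigidity} we prove that certain harmonic volumes are constant (Proposition \ref{prop:constant}), and then that they vanish (Proposition \ref{prop:vanishing}). Theorem \ref{thm:even-type} is proved in Section \ref{sec:proof}. In Section \ref{sec:types} we compare different polarization types, and we deduce Theorem \ref{thm:main} and its corollaries.

\subsection{Notation}
We work over $\C$. Curves are smooth, projective and connected, and $J(C)$ is the Jacobian of the curve $C$. An integral homology or cohomology class is \emph{algebraic} if it is the class of an algebraic cycle with integer coefficients. A property holds for a \emph{very general} point of an irreducible variety if it holds outside a countable union of proper closed subvarieties. A \emph{type} is a sequence $\delta=(d_1,\dots,d_g)$ of positive integers such that $d_i$ divides $d_{i+1}$. We write $v_p$ for the $p$-adic valuation and $M^\vee$ for the dual of a lattice, vector space or vector bundle $M$. For a compact real torus $\T$, we identify $H^k(\T,\Z)=\bigwedge^kH^1(\T,\Z)$ with the group of translation-invariant $k$-forms with integral periods.

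\section{Preliminaries on abelian varieties}\label{sec:prelim}

\subsection{Factorizations through Jacobians}
Let $B$ be an abelian variety of dimension $g$ and set $H\coloneqq H^1(B,\Z)$, so that $H^1(B\times\widehat{B},\Z)=H\oplus H^\vee$. Let
\[
c_B\in H_2(B\times\widehat{B},\Z)
\]
be the class which vanishes on $\bigwedge^2H$ and on $\bigwedge^2H^\vee$, and which takes the value $\xi(x)$ on $x\wedge\xi$ for all $x\in H$ and $\xi\in H^\vee$. If $(\varepsilon_k)$ is a basis of $H$ with dual basis $(\varepsilon_k^*)$, then $c_1(\mc{P})=\pm\sum_k\varepsilon_k\wedge\varepsilon_k^*$. Therefore $c_B$ is Poincar\'e dual to $\pm c_1(\mc{P})^{2g-1}/(2g-1)!$. In particular, $(2g-1)!\,c_B$ is algebraic.

The case $n=1$ of the next lemma is due to Beckmann--de Gaay Fortman \cite{BdGF} and Voisin \cite{Voi22}. A version localized at a set of primes, valid over any field, is proved by Scavia--Suzuki \cite[Theorem 5.2]{SS}.

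\begin{lem}\label{lem:cycle}
Let $n$ be an integer. Multiplication by $n$ on $B$ factors through a product of Jacobians if and only if $nc_B$ is algebraic. Both conditions hold if and only if $e(B)$ divides $n$.
\end{lem}

\begin{proof}
Let $C$ be a curve and let $(f,f')\colon C\to B\times\widehat{B}$ be a morphism. We obtain homomorphisms
\[
(f')^*\colon B=\Pic^0(\widehat{B})\to J(C),\qquad f_*\colon J(C)\to B,
\]
and every pair of homomorphisms $B\to J(C)\to B$ is of this form. Up to a universal sign, the composite acts on $H_1(B,\Z)=H^\vee$ by sending $\xi$ to the linear form $x\mapsto\int_Cf^*x\wedge (f')^*\xi$. The endomorphisms which factor through a product of Jacobians are the integral combinations of such composites. Thus multiplication by $n$ is one of them if and only if there is a $1$-cycle $Z=\sum_jm_j(f_j,f_j')_*[C_j]$ such that $\int_Zx\wedge\xi=n\xi(x)$ for all $x$ and $\xi$.

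A cycle of class $nc_B$ has this property. Conversely, if $Z$ has this property, then
\[
Z-\sum_jm_j(f_j,0)_*[C_j]-\sum_jm_j(0,f_j')_*[C_j]
\]
has class $nc_B$. The last assertion holds because the integers $n$ in question form an ideal.
\end{proof}

\begin{lem}\label{lem:functorial}
Let $B$ and $B'$ be abelian varieties.
\begin{enumerate}
\item If $B$ is a direct summand of $B'$, then $e(B)$ divides $e(B')$.
\item If there is an isogeny $B\to B'$ of degree prime to $p$, then $v_p(e(B))=v_p(e(B'))$.
\end{enumerate}
\end{lem}

\begin{proof}
If multiplication by $m$ on $B$ factors through $B'$, then $e(B)$ divides $m\,e(B')$. For (1), take $m=1$. For (2), take $m$ to be the degree of the isogeny, and then exchange $B$ and $B'$.
\end{proof}

\subsection{Families of polarized abelian varieties}\label{subsec:families}
Fix a type $\delta=(d_1,\dots,d_g)$. Let $H$ be a lattice with basis $\varepsilon_1,\dots,\varepsilon_{2g}$, let $V\coloneqq H\otimes\Q$, and let
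\[
\theta\coloneqq\sum_{i=1}^gd_i\,\varepsilon_i\wedge\varepsilon_{g+i}.
\]
Contraction with $\theta$ is an isomorphism $\iota\colon V^\vee\to V$. We equip $V$ with the symplectic form for which the planes $\Q\varepsilon_i\oplus\Q\varepsilon_{g+i}$ are mutually orthogonal and
\begin{equation}\label{eq:form}
\langle\varepsilon_i,\varepsilon_{g+i}\rangle=d_g/d_i.
\end{equation}
Then $\langle\iota(\xi),-\rangle=\pm d_g\,\xi$ for all $\xi\in V^\vee$, and $\Sp(V)$ is the stabilizer of $\theta$.

Let $\mf{H}$ be the Siegel space of Hodge structures of type $\{(1,0),(0,1)\}$ on $H$ for which $\theta$ is a positive $(1,1)$-class. A point $\tau\in\mf{H}$ defines an abelian variety $B_\tau$ with $H^1(B_\tau,\Z)=H$ and with a polarization $\theta$ of type $\delta$. The polarization isogeny $B_\tau\to\widehat{B}_\tau$ induces $\pm\iota$ on $H^1$. Fix a torsion-free congruence subgroup $\Gamma$ of the stabilizer of $H$ in $\Sp(V)$. The quotient $\mc{A}_\delta\coloneqq\Gamma\backslash\mf{H}$ is a smooth connected quasi-projective variety, and it carries a universal abelian scheme $\mc{B}$. We set $\mc{X}\coloneqq\mc{B}\times_{\mc{A}_\delta}\widehat{\mc{B}}$.

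\begin{lem}\label{lem:spread}
There is a positive integer $e(\delta)$ with the following properties.
\begin{enumerate}
\item For every abelian variety $B$ with a polarization of type $\delta$, the integer $e(B)$ divides $e(\delta)$. Equality holds if $B$ is very general.
\item There exist a connected finite \'etale cover $S$ of a dense Zariski open subset of $\mc{A}_\delta$, smooth projective families of curves $\mc{C}_j\to S$, morphisms $f_j\colon\mc{C}_j\to\mc{X}_S$ over $S$, and integers $m_j$, such that for all $s\in S$ the cycle
\[
Z_s\coloneqq\sum_jm_j(f_{j,s})_*[\mc{C}_{j,s}]
\]
has class $e(\delta)\,c_{\mc{B}_s}$.
\end{enumerate}
\end{lem}

\begin{proof}
The classes $c_{\mc{B}_s}$ form a global section of the local system of second homology groups of $\mc{X}\to\mc{A}_\delta$. Fix an integer $n$. The pairs of effective $1$-cycles in a fiber of $\mc{X}$ whose difference has class $nc_{\mc{B}_s}$ are parametrized by countably many components of a product of relative Chow varieties, each of which is proper over $\mc{A}_\delta$. Hence either one of these components surjects onto $\mc{A}_\delta$, or $nc_{\mc{B}_s}$ is not algebraic for very general $s$.

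Let $e(\delta)$ be the positive generator of the ideal of those $n$ for which $nc_{\mc{B}_s}$ is algebraic for all $s$. This ideal contains $(2g-1)!$. Assertion (1) now follows from Lemma \ref{lem:cycle}. For $n=e(\delta)$, a component which surjects onto $\mc{A}_\delta$ gives a $1$-cycle on the geometric generic fiber of $\mc{X}$. The normalizations of its components are defined over a finite extension of $\C(\mc{A}_\delta)$, and we obtain (2) by spreading them out.
\end{proof}

\section{Volumes enclosed by surfaces in real tori}\label{sec:volumes}

This section contains the two facts about real tori that we need: an isoperimetric inequality, and the computation of the volume enclosed by a sum of flat tori.

Let $\T$ be a compact real torus. By a \emph{surface in $\T$} we mean a finite formal sum $z=\sum_jm_j(f_j\colon\Sigma_j\to\T)$, where the $m_j$ are integers, the $\Sigma_j$ are closed oriented surfaces, and the $f_j$ are smooth maps. Choosing smooth singular fundamental cycles of the $\Sigma_j$, we view $z$ as a smooth singular $2$-cycle. If $z$ is homologous to zero, we choose a smooth singular $3$-chain $\Delta$ with $\partial\Delta=z$, and we define
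\[
I(z)\colon H^3(\T,\Z)\to\R/\Z,\qquad\lambda\mapsto\int_\Delta\lambda.
\]
This does not depend on $\Delta$, since $\lambda$ has integral periods. It does not depend on the fundamental cycles either, since $3$-forms vanish on the $\Sigma_j$. For the same reason, $I(z)=0$ if $z$ lies in a $2$-dimensional subtorus and is homologous to zero there. The map $I$ is additive, and $I(\pi_*z)(\lambda)=I(z)(\pi^*\lambda)$ for every homomorphism of tori $\pi$.

For a surface $z$ in $\R^3/\Z^3$, we let $\area(z)\coloneqq\sum_j|m_j|\area(f_j)$, where areas are taken with multiplicity and with respect to the Euclidean metric. If $z$ is homologous to zero, we put $\vol(z)\coloneqq I(z)(dt)$, where $dt\coloneqq dt_1\wedge dt_2\wedge dt_3$.

\begin{lem}\label{lem:isoperimetric}
Let $z$ be a surface in $\R^3/\Z^3$ which is homologous to zero. The distance from $\vol(z)$ to $0$ in $\R/\Z$ is at most $\area(z)$.
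\end{lem}

\begin{proof}
Write $z=\partial\Delta$. For almost every point $t$, let $w(t)\in\Z$ be the number of preimages of $t$ in the simplices of $\Delta$, counted with signs and multiplicities. By the area formula, $w$ is integrable and $\int_\Delta\phi\,dt=\int w\phi\,dt$ for every smooth function $\phi$. In particular, the mean value $\overline{w}$ of $w$ represents $\vol(z)$.

Let $h\in\R^3$. Stokes' theorem, applied to the contraction of $\phi\,dt$ with $h$, gives
\[
\Bigl|\int w\,\partial_h\phi\,dt\Bigr|\leq|h|\cdot\area(z)\cdot\sup|\phi|.
\]
Replacing $\phi$ by $\int_0^1\phi(\,\cdot+rh)\,dr$ and then taking the supremum over all $\phi$ with $|\phi|\leq 1$, we get
\[
\int|w(t-h)-w(t)|\,dt\leq|h|\cdot\area(z).
\]
We average over $h\in[-1/2,1/2]^3$, where $|h|<1$, and find that $\int|w-\overline{w}|\,dt\leq\area(z)$. As $w$ takes integer values, the left-hand side is at least the distance from $\overline{w}$ to $\Z$.
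\end{proof}

Let $H$ be as in \S\ref{subsec:families}. From now on, $\T$ denotes the real torus with $H^1(\T,\Z)=H\oplus H^\vee$. The bases $(\varepsilon_k)$ and $(\varepsilon_k^*)$ provide coordinates on $\T$. Let $\T_k\subset\T$ be the coordinate $2$-torus corresponding to the pair $(\varepsilon_k,\varepsilon_k^*)$, oriented by $\varepsilon_k\wedge\varepsilon_k^*$. The surface
\[
z_0\coloneqq\sum_{k=1}^{2g}\T_k
\]
has class $c_{B_\tau}$ under the identification of $\T$ with $B_\tau\times\widehat{B}_\tau$. Given $x=\sum x_k\varepsilon_k$ and $y=\sum y_k\varepsilon_k$ in $H$ and $\xi=\sum\xi_k\varepsilon_k^*$ in $H^\vee$, we let
\[
\pi_{x,y,\xi}\colon\T\to\R^3/\Z^3
\]
be the homomorphism which pulls back $dt_1,dt_2,dt_3$ to $x,y,\xi$, and we set
\[
\kappa(x,y,\xi)\coloneqq\sum_{k=1}^{2g}x_ky_k\xi_k.
\]

\begin{lem}\label{lem:flat}
Suppose that $\xi(x)=\xi(y)=0$. Then $(\pi_{x,y,\xi})_*z_0$ is homologous to zero, and its volume is $\kappa(x,y,\xi)/2$ in $\R/\Z$.
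\end{lem}

\begin{proof}
For integers $p,q,r$, let $P(p,q,r)$ be the surface
\[
\R^2/\Z^2\to\R^3/\Z^3,\qquad(t,t')\mapsto(pt,qt,rt').
\]
We have $(\pi_{x,y,\xi})_*z_0=\sum_kP(x_k,y_k,\xi_k)$. Consider the product of the triangle with vertices $(0,0)$, $(p,0)$, $(p,q)$ and the loop $t'\mapsto rt'$. Its boundary is $P(p,0,r)+P(0,q,r)-P(p,q,r)$, and its signed volume is $pqr/2$. The surface $\sum_kP(x_k,0,\xi_k)$ lies in the subtorus $t_2=0$ and has degree $\xi(x)=0$ over it. It is therefore homologous to zero, with volume zero. The same holds for $\sum_kP(0,y_k,\xi_k)$. Summing over $k$ proves the lemma; signs do not matter because $1/2=-1/2$ in $\R/\Z$.
\end{proof}

\section{Rigidity and vanishing of harmonic volumes}\label{sec:rigidity}

Throughout this section we assume that $g\geq3$, and we keep the notation of \S\ref{subsec:families}. Our aim is Proposition \ref{prop:vanishing}, which concerns the following triples.

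\begin{df}
A triple $(x,y,\xi)\in H\times H\times H^\vee$ is \emph{admissible} if $\langle x,y\rangle=0$ and $\iota(\xi)\in\Q x+\Q y$.
\end{df}

For an admissible triple we have $\xi(x)=\xi(y)=0$. Let
\[
W\subset\textstyle\bigwedge^2V\otimes V^\vee\subset H^3(\T,\Q)
\]
be the $\Q$-span of the tensors $x\wedge y\otimes\xi$, for $(x,y,\xi)$ admissible. Identify $V^\vee$ with $V$ by $\iota$. The non-zero tensors of this kind are then, up to scalars, the tensors $x\wedge y\otimes x$ with $x,y\in V$ linearly independent and orthogonal. By Witt's theorem the latter form a single orbit under $\Sp(V)$, namely that of a highest weight vector of weight $(2,1,0,\dots,0)$. Hence $W$ is the absolutely irreducible representation of $\Sp(V)$ with this highest weight. It defines a subvariation of Hodge structure of $H^3(B_\tau\times\widehat{B}_\tau,\Q)$ over $\mf{H}$.

\subsection{The Koszul complex}
Fix $\tau\in\mf{H}$, let $T$ be the holomorphic tangent space of $\mf{H}$ at $\tau$, and write $W_j\coloneqq W^{3-j,j}$. The infinitesimal variation of Hodge structure $T\otimes W_j\to W_{j+1}$ makes $W_\C=\bigoplus_jW_j$ a graded $\Sym(T)$-module.

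The next lemma is a special case of Kostant's theorem \cite{Kos}. The use of such computations for cycles on generic abelian varieties goes back to Nori \cite{Nor} and Fakhruddin \cite{Fak}; see also Keast--Kerr \cite{KK}.

\begin{lem}\label{lem:koszul}
The map $T\otimes W_{j-1}\to W_j$ is surjective for all $j\geq1$, and the Koszul complex
\[
\textstyle\bigwedge^2T\otimes W_{j-2}\to T\otimes W_{j-1}\to W_j
\]
is exact in the middle for all $j\geq2$.
\end{lem}

\begin{proof}
Write $\mf{sp}(V_\C)=\mf{p}^-\oplus\mf{k}\oplus\mf{p}^+$, where $\mf{k}\cong\mf{gl}_g$ preserves the Hodge decomposition, $\mf{p}^-$ maps $V^{1,0}$ to $V^{0,1}$, and $\mf{p}^+$ maps $V^{0,1}$ to $V^{1,0}$. We have $T=\mf{p}^-$, and the module structure above is given by the action of this abelian Lie algebra. Choose a Cartan subalgebra of $\mf{k}$ and simple roots $\alpha_1,\dots,\alpha_g$ such that $\alpha_1,\dots,\alpha_{g-1}$ are roots of $\mf{k}$ and the long root $\alpha_g$ occurs in $\mf{p}^+$. Let $Y_i$ be a root vector for $-\alpha_i$.

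Let $\mu=(2,1,0,\dots,0)$. By \cite[Theorem 21.4]{Hum}, $W_\C$ is the quotient of the Verma module with highest weight vector $w$ of weight $\mu$ by the submodule generated by the vectors
\[
Y_i^{\mu(\alpha_i^\vee)+1}w,\qquad1\leq i\leq g,
\]
each of which is killed by all positive root vectors. Dividing only by the vectors with $i<g$ yields the generalized Verma module $\Sym(T)\otimes W_0$. The number $\mu(\alpha_g^\vee)$ is the last coordinate of $\mu$, which is zero because $g\geq3$. By the Poincar\'e--Birkhoff--Witt theorem, the kernel of $\Sym(T)\otimes W_0\to W_\C$ is therefore $\Sym(T)\cdot U(\mf{k})\cdot Y_gw$.

Thus the $\Sym(T)$-module $W_\C$ has generators in degree $0$ and relations in degree $1$. In other words, $\Tor_i^{\Sym(T)}(W_\C,\C)$ is concentrated in degree $i$ for $i=0,1$. Computing these groups with the Koszul resolution of $\C$ gives the lemma.
\end{proof}

\subsection{Constancy}
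Set $n\coloneqq e(\delta)$, and let $S$ and $Z_s$ be as in Lemma \ref{lem:spread}(2). After shrinking $S$, we may assume that the images of the $f_j$ are flat over $S$. Let $\widetilde{S}$ be the universal cover of $S$ and let $\tau\colon\widetilde{S}\to\mf{H}$ be the period map. The preimage in $\mf{H}$ of a dense Zariski open subset of $\mc{A}_\delta$ is connected and dense, and $\tau$ is a covering map onto such a preimage. In particular:
\begin{equation}\label{eq:dense}
\text{$\tau$ is a local biholomorphism with dense image.}
\end{equation}
Moreover, the image of $\pi_1(S)$ in $\Gamma$ has finite index. By Borel's density theorem, it is Zariski dense in $\Sp(V)$.

For $s\in\widetilde{S}$, the real Lie group underlying $\mc{X}_s=B_{\tau(s)}\times\widehat{B}_{\tau(s)}$ is $\T$. We may thus regard $Z_s$ as a surface in $\T$, homologous to $nz_0$, and define
\[
\nu_s\coloneqq I(Z_s-nz_0)\colon H^3(\T,\Z)\to\R/\Z.
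\]
Since the families $\mc{C}_j\to S$ are locally trivial in the smooth category, $\nu_s(\lambda)$ is a continuous function of $s$ for every $\lambda$.

\begin{prop}\label{prop:constant}
For every $\lambda\in W\cap H^3(\T,\Z)$, the function $s\mapsto\nu_s(\lambda)$ is constant on $\widetilde{S}$.
\end{prop}

\begin{proof}
Consider the homologically trivial algebraic cycle $Z_s'\coloneqq Z_s-(-1)_*Z_s$. The map $-1$ preserves each $\T_k$ and its orientation, so that $I(z_0-(-1)_*z_0)=0$. It also acts by $-1$ on $H^3(\T,\Z)$. Hence $I(Z_s')=2\nu_s$. By continuity, it suffices to prove that $I(Z_s')(\lambda)$ is constant.

Let $\mc{W}$ be the holomorphic vector bundle on $\widetilde{S}$ defined by $W$, with its flat connection $\nabla$ and its Hodge filtration $F^\bullet$. Let $G^j\subset\mc{W}^\vee$ be the annihilator of $F^{4-j}$. Then $G^0=\mc{W}^\vee$, $G^4=0$ and $\nabla G^j\subset G^{j-1}\otimes\Omega^1$, and the fibers of $G^j/G^{j+1}$ are the spaces $W_j^\vee$. By \eqref{eq:dense}, the complex of vector bundles
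\begin{equation}\label{eq:graded}
G^j/G^{j+1}\to(G^{j-1}/G^j)\otimes\Omega^1\to(G^{j-2}/G^{j-1})\otimes\Omega^2
\end{equation}
induced by $\nabla$ is fiberwise dual to the complex of Lemma \ref{lem:koszul}. So its first map is injective for $j\geq1$, and it is exact in the middle for $j\geq2$.

Let $\Lambda\subset W^\vee$ be the image of $H_3(\T,\Z)$. Integration over a chain with boundary $Z_s'$ defines an element $\rho_s\in W_\R^\vee/\Lambda$. Its image under the isomorphism
\begin{equation}\label{eq:real}
W_\R^\vee/\Lambda\xrightarrow{\sim}W_\C^\vee/(G^2_s+\Lambda)=(F^2_s)^\vee/\Lambda
\end{equation}
is the restriction to $W$ of the Abel--Jacobi invariant of $Z_s'$. By Griffiths' theorem, the Abel--Jacobi invariants of a family of homologically trivial cycles form a holomorphic and horizontal section of the family of intermediate Jacobians; see \cite[Chapter 7]{Voi03}. In our notation, this says that the section $\rho$ of $\mc{W}^\vee/(G^2+\Lambda)$ locally lifts to a holomorphic section $\varphi$ of $\mc{W}^\vee$ with $\nabla\varphi\in G^1\otimes\Omega^1$.

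We claim that $\varphi$ may be chosen to be flat. Suppose that $\nabla\varphi\in G^{j-1}\otimes\Omega^1$ for some $2\leq j\leq4$. Since $\nabla^2=0$, the class of $\nabla\varphi$ is killed by the second map of \eqref{eq:graded}. Hence there is locally a section $\psi$ of $G^j\subset G^2$ such that $\nabla(\varphi-\psi)\in G^j\otimes\Omega^1$, and $\varphi-\psi$ is again a lift of $\rho$. Doing this for $j=2,3,4$ proves the claim.

By the injectivity of the first map of \eqref{eq:graded}, the bundle $G^2$ has no non-zero flat local section. A flat local lift of $\rho$ is therefore unique modulo $\Lambda$. As $\widetilde{S}$ is connected, all these lifts define the same element $\varphi\in W_\C^\vee/\Lambda$. This element is invariant under $\pi_1(S)$, because the cycles $Z_s'$ form a family over $S$. The imaginary part of $\varphi$ is then an invariant vector of $W_\R^\vee$. It is zero, since the monodromy is Zariski dense and $W$ is irreducible and non-trivial. Thus $\varphi\in W_\R^\vee/\Lambda$, and \eqref{eq:real} gives $\rho_s=\varphi$ for all $s$. We conclude that $I(Z_s')(\lambda)=\varphi(\lambda)$ is independent of $s$.
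\end{proof}

\subsection{Vanishing}
We now evaluate these constants by approaching a cusp. This step is an archimedean counterpart of the way in which Bloch--Esnault \cite{BE} constrain torsion classes by $p$-adic specialization.

\begin{prop}\label{prop:vanishing}
For every admissible triple $(x,y,\xi)$ and every $s\in\widetilde{S}$, we have $\vol((\pi_{x,y,\xi})_*Z_s)=0$. Equivalently,
\[
\nu_s(x\wedge y\otimes\xi)=\frac{n}{2}\,\kappa(x,y,\xi)\quad\text{in $\R/\Z$.}
\]
\end{prop}

\begin{proof}
Write $\pi\coloneqq\pi_{x,y,\xi}$. By Lemma \ref{lem:flat}, the surface $\pi_*Z_s$ is homologous to zero and
\[
\vol(\pi_*Z_s)=\nu_s(x\wedge y\otimes\xi)+\frac{n}{2}\,\kappa(x,y,\xi).
\]
So the two assertions are equivalent, and $\vol(\pi_*Z_s)$ is independent of $s$ by Proposition \ref{prop:constant}. In view of Lemma \ref{lem:isoperimetric}, it remains to show that $\area(\pi_*Z_s)$ takes arbitrarily small values.

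For $\tau\in\mf{H}$, give $B_\tau$ the flat K\"ahler metric with K\"ahler form $\theta$, and let $\|\cdot\|_\tau$ be the induced norm on the space $V_\R$ of invariant $1$-forms. Give $\widehat{B}_\tau$ the metric for which the polarization isogeny is a local isometry, and give $B_\tau\times\widehat{B}_\tau$ the product metric. Its K\"ahler class in $H^2(\T,\Q)$ does not depend on $\tau$. The area of a holomorphic curve is the integral of the K\"ahler form, so the number
\[
D\coloneqq\sum_j|m_j|\area(f_{j,s})
\]
does not depend on $s$. The square of the Lipschitz constant of $\pi$ is at most the sum of the squared norms of the forms $x$, $y$ and $\xi$. Therefore
\begin{equation}\label{eq:area}
\area(\pi_*Z_s)\leq D\cdot\bigl(\|x\|_{\tau(s)}^2+\|y\|_{\tau(s)}^2+\|\iota(\xi)\|_{\tau(s)}^2\bigr).
\end{equation}

Since the triple is admissible, the vectors $x$, $y$ and $\iota(\xi)$ lie in an isotropic subspace $U\subset V_\R$. For every $r>0$ there is an element $\gamma_r\in\Sp(V_\R)$ which acts on $U$ as multiplication by $r$. For $\tau_0\in\mf{H}$ and $w\in U$ we have
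\[
\|w\|_{\gamma_r\tau_0}=\|\gamma_r^{-1}w\|_{\tau_0}=r^{-1}\|w\|_{\tau_0}.
\]
Hence the continuous function $\tau\mapsto\|x\|_\tau^2+\|y\|_\tau^2+\|\iota(\xi)\|_\tau^2$ has infimum $0$ on $\mf{H}$. By \eqref{eq:dense}, the right-hand side of \eqref{eq:area} has infimum $0$ on $\widetilde{S}$.
\end{proof}

\section{Proof of Theorem \ref{thm:even-type}}\label{sec:proof}

Proposition \ref{prop:vanishing} says that, on admissible triples, $n\kappa/2$ is an additive function of the tensor $x\wedge y\otimes\xi$. We show that this imposes a parity condition on $n$. The function $\kappa$ is closely related to the $2$-torsion characteristic class of a lattice defined by Charlap--Vasquez \cite{CV}, whose analogue for abelian varieties over non-closed fields is studied by Petrov--Skorobogatov \cite{PS}. We will not need this relation.

\begin{lem}\label{lem:lattice}
Let $g\geq2$, let $d\coloneqq d_g/d_1$, and let $n$ be an integer. Suppose that there is a homomorphism $\nu\colon\bigwedge^2H\otimes H^\vee\to\R/\Z$ such that
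\[
\nu(x\wedge y\otimes\xi)=\frac{n}{2}\,\kappa(x,y,\xi)
\]
for all admissible triples $(x,y,\xi)$. Then $(d+1)n$ is even.
\end{lem}

\begin{proof}
Set $a\coloneqq\varepsilon_g$, $b\coloneqq\varepsilon_{2g}$, $u\coloneqq\varepsilon_1$ and $v\coloneqq\varepsilon_{g+1}$, and let $a^*,b^*,u^*,v^*$ be the corresponding members of the dual basis. By \eqref{eq:form}, we have $\langle a,b\rangle=1$ and $\langle u,v\rangle=d$.

Let $x,y$ be linearly independent integral combinations of $a,b,u,v$, and let $\xi$ be an integral combination of $a^*,b^*,u^*,v^*$. If
\begin{equation}\label{eq:test}
\langle x,y\rangle=\xi(x)=\xi(y)=0,
\end{equation}
then $(x,y,\xi)$ is admissible. Indeed, $\Q x+\Q y$ is a Lagrangian plane in the span of $a,b,u,v$, and $\iota(\xi)$ is a vector in this span which is orthogonal to it. All the triples below satisfy \eqref{eq:test}.

Call a tensor \emph{elementary} if it has the form $\pm\,p\wedge q\otimes r^*$ with $p\in\{a,b\}$, $q\in\{u,v\}$ and $r\in\{a,b,u,v\}\setminus\{p,q\}$. The triple $(p,q,r^*)$ is admissible and $\kappa(p,q,r^*)=0$, so $\nu$ vanishes on elementary tensors. We also set
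\[
\omega\coloneqq d\,a\wedge b-u\wedge v.
\]

For $\alpha,\beta\in\{0,1\}$, consider first the triple
\[
x=a+\alpha v,\qquad y=u+d\alpha b+\beta v,\qquad\xi=v^*-\alpha a^*-\beta u^*.
\]
It has $\kappa=\alpha\beta$, and its tensor is
\[
R(\alpha,\beta)=(a\wedge u+\alpha\,\omega+\beta\,a\wedge v+d\alpha^2\,v\wedge b)\otimes(v^*-\alpha a^*-\beta u^*).
\]
We have
\[
R(1,1)-R(1,0)-R(0,1)+R(0,0)=-\omega\otimes u^*-a\wedge v\otimes a^*-d\,v\wedge b\otimes u^*,
\]
and $v\wedge b\otimes u^*$ is elementary. It follows that $\nu(\omega\otimes u^*+a\wedge v\otimes a^*)=n/2$. We may repeat this computation with $(u,v,u^*,v^*)$ replaced by $(v,-u,v^*,-u^*)$, since this substitution preserves the symplectic form, the bivector $\omega$ and the parity of $\kappa$. We obtain
\begin{equation}\label{eq:first}
\nu(\omega\otimes v^*-a\wedge u\otimes a^*)=n/2.
\end{equation}
Next, we expand
\begin{align*}
R(1,0)={}&a\wedge u\otimes v^*-d\,v\wedge b\otimes a^*\\
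&+(\omega\otimes v^*-a\wedge u\otimes a^*)-(\omega\otimes a^*-d\,v\wedge b\otimes v^*).
\end{align*}
The two terms in the first line are multiples of elementary tensors, and $\nu(R(1,0))=0$. Thus \eqref{eq:first} gives
\begin{equation}\label{eq:second}
\nu(\omega\otimes a^*-d\,v\wedge b\otimes v^*)=n/2.
\end{equation}

We now compute the left-hand side of \eqref{eq:second} in a different way. For $\alpha,\beta\in\{0,1\}$, consider the triple
\[
x=v+d\alpha b,\qquad y=a-\alpha u+\beta b,\qquad\xi=b^*-d\alpha v^*-\beta a^*.
\]
It has $\kappa=d\alpha\beta$, and its tensor is
\[
R'(\alpha,\beta)=(v\wedge a-\alpha\,\omega+\beta\,v\wedge b-d\alpha^2\,b\wedge u)\otimes(b^*-d\alpha v^*-\beta a^*).
\]
This time
\[
R'(1,1)-R'(1,0)-R'(0,1)+R'(0,0)=\omega\otimes a^*-d\,v\wedge b\otimes v^*+d\,b\wedge u\otimes a^*,
\]
and $b\wedge u\otimes a^*$ is elementary. Therefore
\begin{equation}\label{eq:third}
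\nu(\omega\otimes a^*-d\,v\wedge b\otimes v^*)=dn/2.
\end{equation}
Comparing \eqref{eq:second} and \eqref{eq:third}, we find that $(d+1)n/2$ is an integer.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:even-type}]
Let $\delta=(d_1,\dots,d_g)$ and $n=e(\delta)$, so that $e(B)=n$ by Lemma \ref{lem:spread}(1). Choose any $s\in\widetilde{S}$. By Proposition \ref{prop:vanishing}, the restriction of $\nu_s$ to $\bigwedge^2H\otimes H^\vee$ satisfies the assumption of Lemma \ref{lem:lattice}. Hence $(d_g/d_1+1)n$ is even. As $d_g/d_1$ is even, so is $n$.
\end{proof}

\begin{rem}
The assumption $g\geq3$ is used only in Lemma \ref{lem:koszul}. That lemma is false for $g=2$, and we do not know whether Theorem \ref{thm:even-type} holds for abelian surfaces.
\end{rem}

\section{Change of polarization type and proof of Theorem \ref{thm:main}}\label{sec:types}

It remains to compare the integers $e(\delta)$ for different types. We write $\mathbf{1}_h$ for the type $(1,\dots,1)$ of length $h$.

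\begin{lem}\label{lem:local}
Let $p$ be a prime, and let $\delta=(d_1,\dots,d_g)$ and $\delta'=(d_1',\dots,d_g')$ be types such that $v_p(d_i/d_1)=v_p(d_i'/d_1')$ for all $i$. Then $v_p(e(\delta))=v_p(e(\delta'))$.
\end{lem}

\begin{proof}
Let $B$ be very general of type $\delta$, with Riemann form $E$. Choose a symplectic basis $\lambda_1,\mu_1,\dots,\lambda_g,\mu_g$ of $H_1(B,\Z)$ with $E(\lambda_i,\mu_i)=d_i$. The rational numbers $r_i\coloneqq(d_i'/d_1')/(d_i/d_1)$ are $p$-adic units. The lattice spanned by the $r_i\lambda_i$ and the $\mu_i$ therefore defines an abelian variety $B'$ which admits an isogeny of degree prime to $p$ from $B$. The form $(d_1'/d_1)E$ is a polarization of type $\delta'$ on $B'$. By Lemmas \ref{lem:functorial}(2) and \ref{lem:spread}(1),
\[
v_p(e(\delta))=v_p(e(B))=v_p(e(B'))\leq v_p(e(\delta')).
\]
The opposite inequality follows by symmetry.
\end{proof}

The next proposition exploits the fact that a direct summand need not be compatible with the polarization.

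\begin{prop}\label{prop:half}
Let $\delta$ be a type of length $g\geq2$, and let $h\coloneqq\lfloor g/2\rfloor$. Then $e(\mathbf{1}_h)$ divides $e(\delta)$.
\end{prop}

\begin{proof}
Fix a prime $p$, and let $q$ be a power of $p$ with $v_p(q)>v_p(d_g)$. Let $A'=\C^h/L$ be a very general principally polarized abelian variety, with Riemann form $E$. Choose a sublattice $L'\subset L$ such that $L/L'\cong\bigoplus_{i=1}^{2h}\Z/d_i$, and let $B\coloneqq A'\times\C^h/L'$. The alternating form
\[
\Psi((x,x'),(y,y'))\coloneqq qE(x,y)+E(x,y')+E(x',y)+qE(x',y')
\]
on $L\oplus L'$ is a polarization of $B$, because the matrix $\left(\begin{smallmatrix}q&1\\1&q\end{smallmatrix}\right)$ is positive definite. Since $E$ is unimodular on $L$, there are bases of $L$ and $L'$ in which the matrix of $\Psi$ is congruent modulo $q$ to
\[
\begin{pmatrix}0&D\\-D&0\end{pmatrix},\qquad D=\operatorname{diag}(d_1,\dots,d_{2h}).
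\]
By the choice of $q$, the type of $\Psi$ has the same $p$-adic valuations as $(d_1,\dots,d_{2h})$. If $g$ is odd, we replace $B$ by its product with an elliptic curve with a polarization of degree $d_g$.

In both cases, $A'$ is a direct summand of an abelian variety $B$ with a polarization of some type $\delta'$ such that $v_p(d_i')=v_p(d_i)$ for all $1\leq i\leq g$. Lemmas \ref{lem:functorial}(1), \ref{lem:spread}(1) and \ref{lem:local} give
\[
v_p(e(\mathbf{1}_h))=v_p(e(A'))\leq v_p(e(B))\leq v_p(e(\delta'))=v_p(e(\delta)).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Apply the construction of \S\ref{subsec:families} to the type $\mathbf{1}_g$, and write $A=B_\tau$. The abelian varieties isogenous to $A$ correspond to the lattices $H'\subset V$, equipped with the Hodge structure $\tau$. For each $H'$, a positive multiple of $\theta$ is a polarization of some type $\delta$ which does not depend on $\tau$. The stabilizers of $H$ and $H'$ in $\Sp(V)$ are commensurable, so $\mc{A}_{\mathbf{1}_g}$ and $\mc{A}_\delta$ have a common finite cover. As there are only countably many lattices $H'$ and $A$ is very general, Lemma \ref{lem:spread}(1) shows that every $B$ isogenous to $A$ satisfies $e(B)=e(\delta)$ for some type $\delta$ of length $g$.

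Assertion (2) now follows from Proposition \ref{prop:half}. We prove (1). If $d_g/d_1$ is even, then $e(\delta)$ is even by Theorem \ref{thm:even-type}. If $d_g/d_1$ is odd, then so are all the $d_i/d_1$. In this case $v_2(e(\delta))=v_2(e(\mathbf{1}_g))$ by Lemma \ref{lem:local}, and this number is positive by Theorem \ref{thm:EGFS}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:hodge}]
(1) The integral Hodge class $c_1(\mc{P})^{2g-1}/(2g-1)!$ is a component of $\ch(\mc{P})$ and is Poincar\'e dual to $\pm c_B$. We conclude by Lemma \ref{lem:cycle} and Theorem \ref{thm:main}(1).

(2) A rational map from a smooth variety to an abelian variety is a morphism. Let $f\colon Y\to B$ be this morphism. The Gysin map $f^!\colon H_1(B,\Z)\to H_1(Y,\Z)/\mathrm{torsion}$ is a morphism of Hodge structures, and $f_*f^!=\deg(f)$. Hence multiplication by $\deg(f)$ on $B$ factors through $\Alb(Y)$, and so the even integer $e(B)$ divides $\deg(f)$.
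\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:minimal}]
Let $(A',\theta)$ be very general of dimension $h=\lfloor g/2\rfloor$, and let $(\lambda_i,\mu_i)$ be a symplectic basis of $H_1(A',\Z)$. Identifying $A'$ with its dual, we have $c_{A'}=\pm\sum_i(\lambda_i\otimes\mu_i-\mu_i\otimes\lambda_i)$. The addition map $A'\times A'\to A'$ sends this class to $\pm2\sum_i\lambda_i\wedge\mu_i$, which is Poincar\'e dual to $\pm2\,\theta^{h-1}/(h-1)!$. By Lemma \ref{lem:cycle}, $N_h$ divides $2e(A')$, and the latter divides $2e(B)$ by Theorem \ref{thm:main}(2).
\end{proof}

\begin{rem}
Theorem \ref{thm:main} concerns the isogeny class of $A$ itself. Lemma \ref{lem:lattice} depends on the existence of a symplectic basis for every lattice in $V$, and our argument does not decide whether an abelian variety isogenous to a higher power of $A$ can be a direct summand of a product of Jacobians.
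\end{rem}

\end{document}
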